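\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\bp}{\{-1,+1\}}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\wsp}{wsp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Polynomials that Sign Represent a Cubic\\ and\\ the Square-Root Barrier for Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For almost every Boolean function of $n$ variables, a real polynomial that agrees with it in sign on $\bp^n$ must have $\Omega(2^n)$ monomials. For explicit functions, the exponent in the lower bound has stood at $n/2$ since Bruck's work of 1990. Neither his spectral bound nor averaging over restrictions can raise it.

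We prove a lower bound of $\Omega(2^{(1/2+\delta)n})$, where $\delta>0$ is an absolute constant, for the cubic function $\Tr(x^7)$ on $\F_{2^n}$ with $n$ odd. The degree and the coefficients are unrestricted, and the bound holds even for weak representations. The main step is a structure theorem: if Bruck's bound is close to tight for a function, then that function correlates with a parity on a large affine subspace.

As a consequence, the same lower bound holds for the size of depth-two circuits with a Threshold gate of arbitrary weights above a layer of parity gates.
\end{abstract}

\section{Introduction}

Fix a finite set $A\subset\Z$ and a function $f:A^n\to\zo$.

\begin{definition}[\cite{MP}]
A real polynomial $P(X_1,\ldots,X_n)$ sign represents $f$ if $(-1)^{f(a)}P(a)>0$ for all $a\in A^n$.
\end{definition}

\begin{definition}[\cite{ABFR}]
The polynomial $P$ weakly represents $f$ if $(-1)^{f(a)}P(a)\geq 0$ for all $a\in A^n$, with strict inequality for at least one $a$.
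\end{definition}

The sparsity of $P$ is its number of monomials. Basu, Bhatnagar, Gopalan and Lipton \cite{BBGL} studied how the sparsity of sign representations depends on $A$, taking parity as the test case. Over $\zo^n$ parity needs all $2^n$ monomials, as Minsky and Papert had shown \cite{MP}. Over $\{1,2\}^n$ it needs exactly $n+1$. Thus for one of the two standard encodings of the Boolean cube, we know an explicit function that is as hard as possible.

The other standard encoding is $A=\bp$, and here much less is known. Parity is now a single monomial, and sparsity measures the size of a Threshold of parities. A counting argument shows that almost all functions need sparsity $\Omega(2^n)$; see \cite{Saks,OS}. Bruck \cite{Bruck} proved that the sparsity is at least the reciprocal of the largest Fourier coefficient of $(-1)^f$. For the inner product function on $n$ variables in all, this gives $2^{n/2}$, the square root of the number of available monomials. By Parseval's identity it never gives more. To our knowledge, no explicit function was known to need $2^{cn}$ monomials for any constant $c>1/2$.

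\subsection{Our Results}

From now on $A=\bp$, and we identify $\bp^n$ with $\F_2^n$ by $X_i=(-1)^{x_i}$. Let $\spr(f)$ and $\wsp(f)$ be the least sparsity of a sign representation and of a weak representation of $f$, respectively. Clearly $\spr(f)\geq\wsp(f)$.

\begin{definition}
Identify $\F_2^n$ with the field $\F_{2^n}$ using any basis, and let $\Tr(y)=\sum_{i=0}^{n-1}y^{2^i}$. Define $f_n:\F_2^n\to\F_2$ by $f_n(x)=\Tr(x^7)$.
\end{definition}

This function is a polynomial of degree at most three over $\F_2$, and it can be evaluated in time polynomial in $n$. Our main result is that it crosses the square-root barrier.

\begin{theorem}\label{main}
Let $\delta=1/22000$. For odd $n$,
$$\spr(f_n)\ \geq\ \wsp(f_n)\ =\ \Omega\bigl(2^{(1/2+\delta)n}\bigr).$$
\end{theorem}

Adding a dummy variable gives the same bound for even $n$. We have not optimized $\delta$, and the result is far from the bound $\Omega(2^n)$ on $\spr(f)$ for a random function.

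We derive Theorem \ref{main} from a statement about all Boolean functions. For an affine subspace $V\subseteq\F_2^n$, let
$$\lambda_V(f)=\max_{\xi\in\F_2^n}\Bigl|\E_{x\in V}(-1)^{f(x)+\xi\cdot x}\Bigr|$$
be the largest correlation of $f$ with a parity on $V$. We write $\lambda(f)$ when $V=\F_2^n$. Bruck's bound reads $\wsp(f)\lambda(f)\geq1$.

\begin{theorem}\label{structure}
There is an absolute constant $c>0$ with the following property. Let $f:\F_2^n\to\zo$ and put $K=\wsp(f)\lambda(f)$. Then some affine subspace $V$ satisfies
$$|V|\geq cK^{-100}\lambda(f)2^n\qquad\text{and}\qquad\lambda_V(f)\geq cK^{-100}.$$
\end{theorem}

In Section \ref{sec:upper} we show that such subspaces are a real obstruction for weak representations. We also show there that averaging over restrictions cannot prove a bound above $2^{n/2}$ for any function. Section \ref{sec:circuits} gives the consequence for circuits.

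\subsection{Our Techniques}

Suppose that $\lambda(f)$ is about $2^{-n/2}$ and that $P$ weakly represents $f$ with $t$ monomials. Since $P$ has the sign of a function with small Fourier coefficients, most of its $\ell_2$ mass lies on about $t$ points. Since $P$ has only $t$ frequencies, the uncertainty principle says that this mass occupies at least about $2^n/t$ points. Comparing the two gives Bruck's bound.

If $t$ is only a little larger than $2^{n/2}$, then $P$ is therefore nearly extremal for the uncertainty principle. We deduce that one of its level sets has large additive energy. The Balog--Szemer\'edi--Gowers theorem and the polynomial Freiman--Ruzsa theorem then give an affine subspace $V$ on which $|P|$ is large on average. We now use the sign condition a second time, on $V$ alone, and find that $f$ correlates with a parity there.

It remains to find a function with nearly optimal Fourier coefficients that also has exponentially small correlation with parities on all affine subspaces of dimension slightly below $n/2$. For $\Tr(x^7)$ the first property is Weil's bound, and the second comes from its third derivative.

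\subsection{Related Work}

Besides \cite{Bruck}, lower bounds on sparsity over $\bp^n$ were given by Krause and Pudl\'ak \cite{KP}, who derive them from lower bounds on degree. O'Donnell and Servedio \cite{OS} study extremal questions for both strong and weak sparsity. Every function of $n\geq2$ variables has a sign representation with at most $\frac34 2^n$ monomials; see \cite{OA}. Forster \cite{Forster} proved a spectral bound on the sign-rank of matrices. It too stops at the square root, as discussed in \cite{AMY}. Our theorem concerns sparsity and does not give a bound on sign-rank.

Several ideas in the proof come from elsewhere. The exact extremizers of the uncertainty principle are characters restricted to cosets; see Donoho and Stark \cite{DS} for cyclic groups. Green and Sanders \cite{GS} used Freiman-type theorems to find cosets in functions of small spectral norm. Bourgain \cite{Bourgain} used additive combinatorics to pass the entropy rate $1/2$ for two-source extractors. Ben-Sasson and Ron-Zewi \cite{BZ} combined affine extractors with the polynomial Freiman--Ruzsa conjecture for the same purpose.

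The function $\Tr(x^7)$ and the threshold $2n/5$ in Section \ref{sec:cubic} are due to Ben-Sasson and Kopparty \cite{BK}, who showed that it is an affine disperser and extractor above roughly that dimension. Lemma \ref{isotropic} is a version of their result, and we include a short proof of the form we need.

\section{Preliminaries}

Replacing $X_i^2$ by $1$ does not change the values of a polynomial on $\bp^n$ and does not increase its sparsity. So we consider only multilinear polynomials. Their monomials are the characters $\chi_\xi(x)=(-1)^{\xi\cdot x}$.

Expectations are uniform, and are over $\F_2^n$ unless stated otherwise. For $g:\F_2^n\to\R$ put $\widehat g(\xi)=\E\, g\chi_\xi$. Then $g=\sum_\xi\widehat g(\xi)\chi_\xi$, and
\begin{equation}\label{eq:fourier}
\sum_\xi\widehat g(\xi)^2=\E\, g^2,\qquad
\sum_\xi\widehat g(\xi)^4=\E_{x,y,z}\,g(x)g(y)g(z)g(x+y+z).
\end{equation}
The first identity shows that $\lambda(f)\geq2^{-n/2}$ for every $f$.

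The additive energy $E(S)$ of $S\subseteq\F_2^n$ is the number of triples $(x,y,z)\in S^3$ with $x+y+z\in S$. Logarithms are to base $2$, and all implied constants are absolute. We use four known theorems.

\begin{theorem}[Balog--Szemer\'edi--Gowers, in the form of \cite{Schoen}]\label{bsg}
Let $S\subseteq\F_2^n$ be nonempty with $E(S)\geq|S|^3/M$. Then there is $S'\subseteq S$ with $|S'|=\Omega(|S|/M)$ and $|S'+S'|=O(M^4|S'|)$.
\end{theorem}

\begin{theorem}[Polynomial Freiman--Ruzsa \cite{GGMT}]\label{pfr}
Let $S\subseteq\F_2^n$ be nonempty with $|S+S|\leq L|S|$. Then $S$ is covered by at most $2L^{12}$ cosets of a subspace of size at most $|S|$.
\end{theorem}

\begin{theorem}[Weil; see \cite{LN}]\label{weil}
If $h\in\F_{2^n}[Y]$ has odd degree $e$, then
$$\Bigl|\sum_{x\in\F_{2^n}}(-1)^{\Tr(h(x))}\Bigr|\leq(e-1)2^{n/2}.$$
\end{theorem}

The last theorem bounds slice rank in terms of analytic rank. Linear bounds of this kind were first proved in \cite{AKZ,CM}.

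\begin{theorem}[Lampert \cite{Lampert}]\label{slice}
Let $U$ be a finite vector space over $\F_2$ and let $\Phi:U^3\to\F_2$ be trilinear. Define $r$ by
$$2^{-r}=\Pr_{a,b\in U}\,[\Phi(a,b,u)=0\text{ for all }u\in U].$$
Then $\Phi$ is a sum of at most $5r+4\log(r+1)+29$ terms, each a linear form in one argument times a bilinear form in the other two.
\end{theorem}

\section{Lower Bounds}

\subsection{Weak Representations Close to Bruck's Bound}

Throughout this subsection, $P$ is a weak representation of $f$ with $t=\wsp(f)$ monomials, and $T$ is the support of $\widehat P$. We write $\lambda=\lambda(f)$ and $K=t\lambda$. Since $P$ is not identically zero, we may multiply it by a positive constant so that
\begin{equation}\label{eq:norm}
\E\,P^2=1/t.
\end{equation}
The first lemma is Bruck's argument, carried out on every affine subspace.

\begin{lemma}\label{local}
We have $|P|\leq1$ everywhere, and $\E_{x\in V}|P(x)|\leq\lambda_V(f)$ for every affine subspace $V$. In particular $\E|P|\leq K/t$ and $K\geq1$.
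\end{lemma}

\begin{proof}
By Cauchy--Schwarz and (\ref{eq:norm}), $\sum_{\xi\in T}|\widehat P(\xi)|\leq1$. Hence $|P|\leq1$. The sign condition says that $|P|=(-1)^fP$, so
$$\E_{x\in V}|P(x)|=\sum_{\xi\in T}\widehat P(\xi)\,\E_{x\in V}(-1)^{f(x)}\chi_\xi(x)\leq\lambda_V(f).$$
Taking $V=\F_2^n$ gives $1/t=\E\,P^2\leq\E|P|\leq\lambda=K/t$.
\end{proof}

Let $J=\lceil\log(4K)\rceil$, so that $1/(8K)<2^{-J}\leq1/(4K)$.

\begin{lemma}\label{energy}
There is a set $S\subseteq\F_2^n$ on which $|P|\geq1/(8K)$, such that
$$|S|\geq\frac{2^n}{4J^2t}\qquad\text{and}\qquad E(S)\geq\frac{|S|^3}{256J^4K^2}.$$
\end{lemma}

\begin{proof}
For $1\leq j\leq J$, let $S_j=\{x:2^{-j}<|P(x)|\leq2^{1-j}\}$, and let $P_j$ equal $P$ on $S_j$ and $0$ elsewhere. Put $P_0=P-\sum_{j=1}^JP_j$. Since $|P|\leq1$, we have $|P_0|\leq2^{-J}$, and so
$$\E\,P_0^2\leq2^{-J}\,\E|P|\leq\frac1{4t}.$$
Consider the seminorm $\|g\|_T=(\sum_{\xi\in T}\widehat g(\xi)^2)^{1/2}$, which is at most $(\E\,g^2)^{1/2}$. We have $\|P\|_T=t^{-1/2}$ and $\|P_0\|_T\leq\frac12t^{-1/2}$. By the triangle inequality, some $j\geq1$ satisfies
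\begin{equation}\label{eq:level}
\|P_j\|_T^2\geq\frac1{4J^2t}.
\end{equation}
Let $S=S_j$, $\tau=2^{-j}$ and $\sigma=|S|/2^n$. On $S$ we have $|P|>\tau>1/(8K)$. Also $\sigma\geq\E\,P_j^2\geq\|P_j\|_T^2$, which gives the bound on $|S|$.

For the energy, apply (\ref{eq:fourier}) to $P_j$ and use $|P_j|\leq2\tau$. Cauchy--Schwarz on the $t$ elements of $T$, followed by (\ref{eq:level}), gives
\begin{equation}\label{eq:energy}
(2\tau)^4\,\frac{E(S)}{2^{3n}}\ \geq\ \sum_{\xi\in T}\widehat{P_j}(\xi)^4\ \geq\ \frac{\|P_j\|_T^4}{t}\ \geq\ \frac1{16J^4t^3}.
\end{equation}
On the other hand, $\sigma\tau\leq\E|P|\leq K/t$ and $\sigma\tau^2\leq\E\,P^2=1/t$. Multiplying the square of the first inequality by the second, we get $\sigma^3\tau^4\leq K^2/t^3$. So (\ref{eq:energy}) yields
$$\frac{E(S)}{2^{3n}}\geq\frac1{256J^4\tau^4t^3}\geq\frac{\sigma^3}{256J^4K^2},$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
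Take $S$ from Lemma \ref{energy} and put $M=256J^4K^2$. Theorem \ref{bsg} gives $S'\subseteq S$ with $|S'|=\Omega(|S|/M)$ and $|S'+S'|=O(M^4|S'|)$. By Theorem \ref{pfr}, $S'$ is covered by $O(M^{48})$ cosets of a subspace of size at most $|S'|$. Let $V$ be the coset containing the most points of $S'$. Then
$$|V|\leq|S|\qquad\text{and}\qquad|S\cap V|=\Omega(|S|/M^{49}).$$
Since $|P|\geq1/(8K)$ on $S$, Lemma \ref{local} gives
$$\lambda_V(f)\geq\E_{x\in V}|P(x)|\geq\frac{|S\cap V|}{8K|V|}=\Omega\Bigl(\frac1{KM^{49}}\Bigr).$$
The lower bound on $|S|$, together with $1/t=\lambda/K$, gives
$$|V|\geq|S\cap V|=\Omega\Bigl(\frac{\lambda2^n}{J^2KM^{49}}\Bigr).$$
Finally, $J^2KM^{49}=O(J^{198}K^{99})=O(K^{100})$, because $K\geq1$ and $J\leq3+\log K$.
\end{proof}

\subsection{The Cubic on Affine Subspaces}\label{sec:cubic}

Let $n$ be odd and write $\F=\F_{2^n}$. For $j\in\Z$, let $x^{[j]}$ be the image of $x$ under the $j$-th power of the automorphism $x\mapsto x^2$. The maps $x\mapsto x^{[j]}$ are additive, and $x^{[j+n]}=x^{[j]}$. Since $x^7=x\cdot x^2\cdot x^4$,
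$$f_n(x)=\sum_{i\bmod n}x^{[i-1]}x^{[i]}x^{[i+1]}.$$
Write $D_ag(x)=g(x+a)+g(x)$. The third derivative of a product of three additive maps is a permanent, which in characteristic two is a determinant. Hence $D_aD_bD_cf_n(x)$ does not depend on $x$, and equals
\begin{equation}\label{eq:phi}
\Phi(a,b,c)=\sum_{i\bmod n}\det
\begin{pmatrix}
a^{[i-1]}&a^{[i]}&a^{[i+1]}\\
b^{[i-1]}&b^{[i]}&b^{[i+1]}\\
c^{[i-1]}&c^{[i]}&c^{[i+1]}
\end{pmatrix}.
\end{equation}
This is an $\F_2$-trilinear form with values in $\F_2$.

\begin{lemma}\label{isotropic}
Let $W\subseteq\F$ be an $\F_2$-subspace of dimension $d$ such that $\Phi$ vanishes on $W^3$. Then $d\leq(2n+12)/5$.
\end{lemma}

\begin{proof}
We may assume $d\geq3$. We use the following fact twice.
\begin{quote}
$(*)$ Let $k\in\Z$ and $\gamma_0,\ldots,\gamma_{d-1}\in\F$. If $\sum_{j=0}^{d-1}\gamma_jx^{[k+j]}=0$ for all $x\in W$, then every $\gamma_j$ is zero.
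\end{quote}
Indeed, the polynomial $\sum_j\gamma_jY^{2^j}$ has degree less than $2^d$, and it vanishes at the $2^d$ points $x^{[k]}$ with $x\in W$.

Let $C$ be the $\F$-linear span of the sequences $(x^{[j]})_{j\in\Z}$ for $x\in W$. All its members have period $n$. By (\ref{eq:phi}) and the $\F$-multilinearity of the determinant, any $u,v,z\in C$ satisfy
\begin{equation}\label{eq:vanish}
\sum_{i=-(d-3)}^{n-d+2}\det
\begin{pmatrix}
u_{i-1}&u_i&u_{i+1}\\
v_{i-1}&v_i&v_{i+1}\\
z_{i-1}&z_i&z_{i+1}
\end{pmatrix}=0.
\end{equation}
Here $i$ runs over $n$ consecutive integers, one of which is $0$.

By $(*)$, the projection of $C$ to any $d$ consecutive positions is all of $\F^d$. So we can choose $u,v\in C$ with
\begin{align*}
u_{-1}&=1,& u_0=u_1=\cdots=u_{d-2}&=0,\\
v_1&=1,& v_0=v_{-1}=\cdots=v_{-(d-2)}&=0.
\end{align*}
In (\ref{eq:vanish}), the terms with $i<0$ have a zero second row, and those with $1\leq i\leq d-3$ have a zero first row. The term $i=0$ equals $z_0$. The remaining terms have $d-2\leq i\leq n-d+2$. So there are $\alpha_j\in\F$ such that
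\begin{equation}\label{eq:relation}
x=\sum_{j=d-3}^{n-d+3}\alpha_jx^{[j]}\qquad\text{for all }x\in W.
\end{equation}
Since $W\neq\{0\}$, this sum is nonempty and some $\alpha_j$ is nonzero. In particular $w=n-2d+6$ is nonnegative. Let $h$ be the largest index with $\alpha_h\neq0$.

Now substitute (\ref{eq:relation}) into its own right side and use the period $n$. This gives
$$x^{[0]}+\sum_{j,k}\alpha_j\alpha_k^{[j]}\,x^{[j+k-n]}=0\qquad\text{for all }x\in W.$$
All the indices $j+k-n$ lie between $-w$ and $w$. The index $2h-n$ is not $0$, because $n$ is odd. By the choice of $h$, its coefficient is $\alpha_h\alpha_h^{[h]}\neq0$. We have thus found a nontrivial relation on $2w+1$ consecutive indices. By $(*)$, $2w+1>d$. Hence $d\leq2n-4d+12$.
\end{proof}

\begin{lemma}\label{extractor}
For odd $n$, every affine subspace $V\subseteq\F_2^n$ satisfies
$$|V|\cdot\lambda_V(f_n)^{20}\leq2^{32}(n+1)^4\,2^{2n/5}.$$
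\end{lemma}

\begin{proof}
Write $V=x_0+U$ with $U$ a linear subspace. Define $r$ as in Theorem \ref{slice} for the restriction of $\Phi$ to $U^3$. The pairs with $a=0$ show that $r\leq n$.

Fix $\xi$, and let $g(u)=(-1)^{f_n(x_0+u)+\xi\cdot(x_0+u)}$ for $u\in U$. The second identity in (\ref{eq:fourier}), applied on $U$, gives
\begin{align*}
\bigl(\E_{u\in U}\,g(u)\bigr)^4
&\leq\E_{a,b,u\in U}\,g(u)g(u+a)g(u+b)g(u+a+b)\\
&=\E_{a,b\in U}\,\E_{u\in U}(-1)^{D_aD_bf_n(x_0+u)}.
\end{align*}
We have $D_aD_bf_n(x_0+u)=D_aD_bf_n(x_0)+\Phi(a,b,u)$. So the inner expectation is zero unless $\Phi(a,b,\cdot)$ vanishes on $U$. It follows that
\begin{equation}\label{eq:ark}
\lambda_V(f_n)^4\leq2^{-r}.
\end{equation}

By Theorem \ref{slice}, on $U^3$ the form $\Phi$ is a sum of $s\leq5r+4\log(n+1)+29$ terms, each having a linear form on $U$ as a factor. Let $W\subseteq U$ be the common kernel of these $s$ linear forms. Then $\dim W\geq\dim U-s$, and $\Phi$ vanishes on $W^3$. By Lemma \ref{isotropic},
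$$\dim U-5r\leq\frac{2n}5+4\log(n+1)+32.$$
By (\ref{eq:ark}), $|V|\cdot\lambda_V(f_n)^{20}\leq2^{\dim U-5r}$, and the lemma follows.
\end{proof}

\subsection{Crossing the Barrier}

\begin{proof}[Proof of Theorem \ref{main}]
Every $\F_2$-linear form on $\F_{2^n}$ is $x\mapsto\Tr(ax)$ for some $a$. So Theorem \ref{weil}, applied to $Y^7+aY$, gives
$$2^{-n/2}\leq\lambda(f_n)\leq6\cdot2^{-n/2},$$
where the left inequality holds for every function. Put $K=\wsp(f_n)\lambda(f_n)$. Theorem \ref{structure} provides an affine subspace $V$ with
$$|V|\geq cK^{-100}2^{n/2}\qquad\text{and}\qquad\lambda_V(f_n)\geq cK^{-100}.$$
Inserting these bounds into Lemma \ref{extractor}, we get
$$c^{21}K^{-2100}\,2^{n/2}\leq2^{32}(n+1)^4\,2^{2n/5}.$$
Hence $K^{2100}=\Omega(2^{n/10}/n^4)$, and so $K=\Omega(2^{n/22000})$. The theorem follows from $\wsp(f_n)=K/\lambda(f_n)\geq K2^{n/2}/6$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

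We record two simple limits on what other arguments can prove. The first shows that some hypothesis about subspaces is needed for a bound like Theorem \ref{main}.

\begin{proposition}
If $f$ agrees with an affine function on an affine subspace $V$, then $\wsp(f)\leq2^n/|V|$.
\end{proposition}

\begin{proof}
Suppose $(-1)^f=\epsilon\chi_\xi$ on $V$, where $\epsilon=\pm1$. Then $\epsilon\chi_\xi 1_V$ weakly represents $f$, and it has $2^n/|V|$ monomials.
\end{proof}

For even $n$, the inner product function has $\lambda=2^{-n/2}$ and is zero on a subspace of dimension $n/2$. Its weak sparsity is therefore exactly $2^{n/2}$, although its Fourier coefficients are as small as possible.

The second limit concerns averaging over restrictions, the type of argument behind the bounds of \cite{KP} and the circuit bounds of \cite{BBGL}. Put $\phi=(-1)^f$. Call a nonzero function $\mu:\F_2^n\to\R_{\geq0}$ a \emph{test}, and say that $\chi_\xi$ \emph{survives} it if $\widehat{\mu\phi}(\xi)\neq0$. If $P$ sign represents $f$, then $\E\,\mu\phi P>0$, so some monomial of $P$ survives each test. Consequently, a distribution on tests under which each monomial survives with probability at most $q$ proves that $\spr(f)\geq1/q$.

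\begin{proposition}
For every $f$ and every such distribution, $1/q\leq2^{n/2}$.
\end{proposition}

\begin{proof}
Let $R_\mu$ be the set of $\xi$ for which $\chi_\xi$ survives $\mu$. Since $|\widehat{\mu\phi}(\xi)|\leq\E\,\mu$,
$$\E\,\mu=\sum_{\xi\in R_\mu}\widehat{\mu\phi}(\xi)\widehat\phi(\xi)\leq\E\,\mu\cdot\sum_{\xi\in R_\mu}|\widehat\phi(\xi)|.$$
So the last sum is at least $1$ for every test. Averaging over $\mu$ gives $1\leq q\sum_\xi|\widehat\phi(\xi)|\leq q2^{n/2}$.
\end{proof}

\section{Circuit Lower Bounds}\label{sec:circuits}

\begin{definition}
A ${\rm THR}\circ{\rm XOR}$ circuit of size $s$ consists of parities $g_1,\ldots,g_s:\zo^n\to\zo$ of arbitrary sets of inputs, and real weights $w_0,\ldots,w_s$ such that $w_0+\sum_iw_ig_i$ never vanishes. Its output is $1$ exactly when this sum is negative.
\end{definition}

\begin{theorem}
For odd $n$, a ${\rm THR}\circ{\rm XOR}$ circuit for $\Tr(x^7)$ has size $\Omega(2^{(1/2+\delta)n})$.
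\end{theorem}

\begin{proof}
Each $g_i$ equals $(1-\chi_\xi)/2$ for some $\xi$. So $w_0+\sum_iw_ig_i$ is a sign representation over $\bp^n$ with at most $s+1$ monomials, and Theorem \ref{main} applies.
\end{proof}

The method relies on $P$ being nearly extremal for the uncertainty principle, and it gives no information when the sparsity is close to $2^n$. Finding an explicit function with $\spr(f)=2^{n-o(n)}$ remains open.

\begin{thebibliography}{99}

\bibitem{AKZ} K.~Adiprasito, D.~Kazhdan and T.~Ziegler. On the Schmidt and analytic ranks for trilinear forms. arXiv:2102.03659, 2021.

\bibitem{AMY} N.~Alon, S.~Moran and A.~Yehudayoff. Sign rank versus VC dimension. In \emph{Proc.\ COLT}, 2016. arXiv:1503.07648.

\bibitem{ABFR} J.~Aspnes, R.~Beigel, M.~Furst and S.~Rudich. The expressive power of voting polynomials. \emph{Combinatorica} 14, 1994.

\bibitem{BBGL} S.~Basu, N.~Bhatnagar, P.~Gopalan and R.~J.~Lipton. Polynomials that sign represent parity and Descartes' rule of signs. arXiv:math/0702773, 2007.

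\bibitem{BK} E.~Ben-Sasson and S.~Kopparty. Affine dispersers from subspace polynomials. In \emph{Proc.\ STOC}, 2009. Full version: ECCC TR10-044.

\bibitem{BZ} E.~Ben-Sasson and N.~Ron-Zewi. From affine to two-source extractors via approximate duality. \emph{SIAM J.\ Comput.} 44, 2015.

\bibitem{Bourgain} J.~Bourgain. More on the sum-product phenomenon in prime fields and its applications. \emph{Int.\ J.\ Number Theory} 1, 2005.

\bibitem{Bruck} J.~Bruck. Harmonic analysis of polynomial threshold functions. \emph{SIAM J.\ Discrete Math.} 3, 1990.

\bibitem{CM} A.~Cohen and G.~Moshkovitz. Structure vs.\ randomness for bilinear maps. \emph{Discrete Analysis}, 2022, Paper No.~12.

\bibitem{DS} D.~L.~Donoho and P.~B.~Stark. Uncertainty principles and signal recovery. \emph{SIAM J.\ Appl.\ Math.} 49, 1989.

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J.\ Comput.\ System Sci.} 65, 2002.

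\bibitem{GGMT} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. \emph{Ann.\ of Math.} 201, 2025.

\bibitem{GS} B.~Green and T.~Sanders. Boolean functions with small spectral norm. \emph{Geom.\ Funct.\ Anal.} 18, 2008.

\bibitem{KP} M.~Krause and P.~Pudl\'ak. Computing Boolean functions by polynomials and threshold circuits. \emph{Comput.\ Complexity} 7, 1998.

\bibitem{Lampert} A.~Lampert. Slice rank and analytic rank for trilinear forms. \emph{Discrete Analysis}, 2025, Paper No.~25. arXiv:2404.19704.

\bibitem{LN} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}, second edition, Theorem 5.38. Cambridge University Press, 1997.

\bibitem{MP} M.~Minsky and S.~Papert. \emph{Perceptrons}. MIT Press, 1969.

\bibitem{OS} R.~O'Donnell and R.~Servedio. Extremal properties of polynomial threshold functions. \emph{J.\ Comput.\ System Sci.} 74, 2008.

\bibitem{OA} E.~Oztop and M.~Asada. On the weight and density bounds of polynomial threshold functions. arXiv:2007.02509, 2020.

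\bibitem{Saks} M.~Saks. Slicing the hypercube. In \emph{Surveys in Combinatorics}. Cambridge University Press, 1993.

\bibitem{Schoen} T.~Schoen. New bounds in Balog--Szemer\'edi--Gowers theorem. \emph{Combinatorica} 35, 2015.

\end{thebibliography}

\end{document}
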